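# No-slip thin films do not rupture, with or without thermal noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that positive solutions of the one-dimensional thin-film equation $u_t+(u^nu_{xxx})_x=0$ stay positive and smooth for all time whenever $n\ge n_0$, for some $n_0<3$. This includes the physical no-slip exponent $n=3$. The previous threshold, $n\ge 7/2$, dates from the mid-1990s. We also prove global well-posedness and strict positivity for the Stratonovich stochastic thin-film equation without an interface potential, for $n_0\le n<6$. The proof rests on a maximum principle, in position and scale, for a localized entropy.

## 1. Introduction

On $\mathbb T=\mathbb R/\mathbb Z$ we consider the thin-film equation

$$u_t+(u^nu_{xxx})_x=0 \tag{1}$$

and its stochastic version

$$du=-(u^nu_{xxx})_x\,dt+\sum_k(u^{n/2}\psi_k)_x\circ dB^k ,\tag{2}$$

where the $B^k$ are independent Brownian motions. The exponent $n=3$ corresponds to the no-slip condition at the substrate. There is no comparison principle, and a basic question is whether a positive film can reach zero height in finite time.

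### Previous results

For (1), Bernis and Friedman [BF] excluded rupture for $n\ge4$. This was improved to $n\ge7/2$ in [BBDK, BBD, BP]. That has remained the best result for general data; see the account in [HJ, §1.3]. Hilder and Jansen [HJ] recently proved that rupture does occur for $0<n<1$. King and Bowen [KB] call the identification of the critical exponent perhaps the most important open question for (1). Their formal and numerical analysis points to $n=2$.

For (2), nonnegative martingale solutions exist for $n\in[2,4)$ under various assumptions [GG, DGGG, S]. These works give neither uniqueness nor strict positivity for all time. Agresti and Sauerbrey [AS] proved local well-posedness. They proved global well-posedness for $n<6$ after adding a strongly repulsive interface potential, which enforces positivity. In [AS, §1.2] they expect that the potential can be removed when $n>7/2$.

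### New results

There is an absolute constant $n_0<3$ for which the following two theorems hold.

**Theorem A.** *Let $n\ge n_0$ and let $u_0\in H^1(\mathbb T)$ be strictly positive. Then (1) has a unique global positive solution $u\in C([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^3)$ with $u(0)=u_0$. It is smooth for $t>0$, and*

$$\inf_{[0,\infty)\times\mathbb T}u\ \ge\ c\big(n,\min u_0,\|u_0\|_{H^1}\big)>0 .$$

*It converges exponentially in $H^1$ to its mean.*

By even reflection, the same holds on an interval with $u_x=u_{xxx}=0$ at the endpoints.

For the noise we make the assumptions of [AS, Theorem 1.13]:

$$\sum_k\|\psi_k\|_{W^{2,\infty}}^2<\infty,\qquad \sum_k\psi_k^2\equiv C_\psi\ \text{ is constant}. \tag{3}$$

Equation (2) then means

$$du=\Big[-(u^nu_{xxx})_x+\tfrac{C_\psi n^2}{8}(u^{n-2}u_x)_x\Big]dt+\sum_k(u^{n/2}\psi_k)_x\,dB^k. \tag{4}$$

**Theorem B.** *Let $n_0\le n<6$ and $\alpha\in(\frac12,1]$, and assume (3). Let $u_0$ be an $\mathcal F_0$-measurable $H^\alpha(\mathbb T)$-valued random variable with $\min u_0>0$ a.s. Then (4) has a pathwise unique, probabilistically strong, global positive solution with initial value $u_0$ and paths in $C([0,\infty);H^\alpha)\cap L^2_{\rm loc}([0,\infty);H^{\alpha+2})$. In particular, a.s., $\inf_{[0,T]\times\mathbb T}u>0$ for every $T<\infty$.*

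Theorem B confirms the expectation of [AS] for $7/2<n<6$ and extends it to the no-slip case. The constant $n_0$ comes from a compactness argument and is not explicit. We do not reach the conjectured threshold $2$.

### The idea

For $n=3$ the classical estimates bound $\int u_x^2$ and $\int u^{-3/2}$. They do not exclude a cusp $u\sim|x|^a$ with $\frac12<a<\frac23$. We control instead, in essence, the Morrey-type quantity

$$\sup_{x_0,\,r}\ r^{-1/2}\int\chi\Big(\frac{x-x_0}{r}\Big)\frac{dx}{u},$$

which is infinite on such cusps. Here $\chi$ is a slowly decaying weight.

For fixed $(x_0,r)$ the integral need not decrease in time. At a maximizing pair, however, $u$ satisfies two stationarity conditions. For a suitable $\chi$, these force the localized entropy dissipation to be strictly positive. At small scales this dissipation also dominates the noise.

The entropy $u^{2-n}$ is from [BF]. Entropies with power weights were combined with Hardy inequalities by Fischer [F] to study waiting times. The first-contact argument is in the spirit of [KNV].

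Sections 2 and 3 prove the sign of the dissipation, Section 4 the maximum principle, and Section 5 the theorems.

## 2. A weighted quadratic form

Define

$$D_n[\varphi;u]=\int (n-1)\varphi\,u''^2+(n-2)\varphi'u'u''-\varphi''uu''\,dx .$$

For a smooth positive solution of (1), two integrations by parts give

$$\frac{d}{dt}\int\varphi\,u^{2-n}=-(n-2)\,D_n[\varphi;u]. \tag{5}$$

In Sections 2 and 3 we work on $\mathbb R$ with the $C^{1,1}$ weight

$$\chi(x)=\begin{cases}\frac14(7-3x^2),&|x|\le1,\\ y^{-3/4},&|x|\ge1,\end{cases}\qquad y:=2|x|-1 .$$

We call $[-1,1]$ the core and the two remaining half-lines the tails. Write $D_n(u)=D_n[\chi;u]$. Then

$$D_n=D_3+(n-3)Q,\qquad Q(u)=\int\chi u''^2+\chi'u'u''.$$

These forms are bounded on the Hilbert space $\mathcal X$ with norm

$$\|u\|_{\mathcal X}^2=\int\chi\Big(u''^2+\frac{u'^2}{1+x^2}+\frac{u^2}{(1+x^2)^2}\Big)dx .$$

Compactly supported functions are dense in $\mathcal X$.

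**Coordinates.** Put $\langle g\rangle=\frac12\int_{-1}^1g$. On the core, each $u\in\mathcal X$ can be written uniquely as

$$u=U+\varepsilon x-\tfrac12(1-x^2)(P+\delta x)+w,\qquad w\in H^2_0(-1,1),$$

with real numbers $U,\varepsilon,P,\delta$. The boundary data are

$$U_\pm:=u(\pm1)=U\pm\varepsilon,\qquad P_\pm:=\pm u'(\pm1)=P\pm(\varepsilon+\delta).$$

Set $\tilde w=w-\frac P{20}(1-x^2)^2$ and $R=\langle\tilde w''^2\rangle^{1/2}$. The Green function of $\partial_x^4$ on $(-1,1)$ with clamped ends has diagonal $(1-x^2)^3/24$. Hence

$$u=U+\varepsilon x-(1-x^2)\Big(\frac{9+x^2}{20}P+\frac x2\delta\Big)+\tilde w,\qquad |\tilde w(x)|\le\frac{(1-x^2)^{3/2}}{\sqrt{12}}R. \tag{6}$$

On the tails put $f_\pm(y)=u(\pm\frac{y+1}2)$, and define $\xi_\pm$ by

$$\frac{69}{40}\int_1^\infty y^{-13/4}f_\pm\,dy=\frac{15}{16}U_\pm+\frac12P_\pm+\xi_\pm . \tag{7}$$

**Lemma 1.** *For $n\in[3,\frac72]$ and $u\in\mathcal X$,*

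$$\tfrac12D_n(u)\ge(1.2P+0.25U)^2+4(\delta-0.3\varepsilon)^2+\tfrac{15}8R^2+6(\xi_+^2+\xi_-^2)-0.7125\,U^2-2.65\,\varepsilon^2. \tag{8}$$

*Moreover, there are constants $c,C>0$ such that*

$$D_n(u)\ge c\|u\|_{\mathcal X}^2-C(U_+^2+U_-^2). \tag{9}$$

All decimals in this lemma and its proof are exact.

*Proof.* We may assume that $u$ has compact support.

*Step 1: the tails of $D_3$.* Let $f=f_\pm$, and put $a=f''$, $b=f'/y$, $g=f/y^2$. The tail contributes

$$8\int_1^\infty y^{-3/4}\Big(2a^2-\tfrac34ab-\tfrac{21}{16}ag\Big)dy$$

to $D_3$. Let

$$S=y^{1/4}\Big(\tfrac14b^2+\tfrac9{40}bg+\tfrac{13}{160}g^2\Big),\qquad \eta=a-\tfrac5{16}b-\tfrac{123}{320}g .$$

Differentiating $S$ gives the identity

$$y^{-3/4}\Big(2a^2-\tfrac34ab-\tfrac{21}{16}ag\Big)=S'+y^{-3/4}\Big(2\eta^2+\frac{880b^2-1240\,bg+471g^2}{51200}\Big). \tag{10}$$

The last bracket is positive definite in $(a,b,g)$, since $620^2<880\cdot471$.

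We have $f(1)=U_\pm$ and $f'(1)=P_\pm/2$. Integration by parts and (7) give $\int_1^\infty y^{-5/4}\eta\,dy=\xi_\pm$. By Cauchy–Schwarz, $\xi_\pm^2\le\frac43\int_1^\infty y^{-3/4}\eta^2dy$. So the tail contributes at least

$$12\xi_\pm^2-8S(1)=12\xi_\pm^2-\tfrac12P_\pm^2-\tfrac9{10}U_\pm P_\pm-\tfrac{13}{20}U_\pm^2 .$$

*Step 2: the core of $D_3$.* Here the integrand equals

$$2\chi u''^2-\tfrac34u'^2+\big(\tfrac32uu'-\tfrac34xu'^2\big)'.$$

Together with Step 1, this gives

$$\tfrac12D_3\ge\big\langle2\chi u''^2-\tfrac34u'^2\big\rangle+\frac12\sum_\pm\Big(12\xi_\pm^2-\tfrac54P_\pm^2+\tfrac35U_\pm P_\pm-\tfrac{13}{20}U_\pm^2\Big). \tag{11}$$

We have $u''=P+3\delta x+w''$ and $2\chi=2+\frac32(1-x^2)$. Use $u''^2\ge2Pu''-P^2$ in the term with the factor $1-x^2$. This gives the first line below; the second is a direct expansion.

$$\begin{aligned}\langle2\chi u''^2\rangle&\ge3P^2+6\delta^2+2\langle w''^2\rangle-6P\langle w\rangle,\\ \langle u'^2\rangle&=\varepsilon^2+\tfrac13P^2+\tfrac15\delta^2+\langle w'^2\rangle-2P\langle w\rangle-6\delta\langle xw\rangle .\end{aligned}\tag{12}$$

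Wirtinger's inequality gives $\langle w'^2\rangle\le\pi^{-2}\langle w''^2\rangle$. Also $\langle w\rangle=\frac16\langle(3x^2-1)w''\rangle$ and $\langle xw\rangle=\frac1{30}\langle(5x^3-3x)w''\rangle$. Thus $\langle w\rangle^2\le\frac1{45}\langle w''^2\rangle$ and $\langle xw\rangle^2\le\frac1{1575}\langle w''^2\rangle$, so that

$$\tfrac92|P\langle w\rangle|\le\tfrac14P^2+\tfrac9{20}\langle w''^2\rangle,\qquad \tfrac92|\delta\langle xw\rangle|\le\tfrac1{10}\delta^2+\tfrac9{280}\langle w''^2\rangle. \tag{13}$$

Since $\frac3{4\pi^2}+\frac9{280}<\frac18$, (12) and the second inequality in (13) yield

$$\big\langle2\chi u''^2-\tfrac34u'^2\big\rangle\ge2.75P^2+5.75\delta^2-0.75\varepsilon^2+\tfrac{15}8\langle w''^2\rangle-\tfrac92P\langle w\rangle .$$

The last two terms equal $\frac{15}8R^2-0.06P^2$. Substituting in (11), we obtain

$$\begin{aligned}\tfrac12D_3\ge{}&1.44P^2+0.6\,UP-0.65\,U^2\\&+4.5\delta^2-1.9\,\varepsilon\delta-2.05\varepsilon^2+\tfrac{15}8R^2+6(\xi_+^2+\xi_-^2).\end{aligned}\tag{14}$$

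*Step 3: the form $Q$.* On a tail,

$$y^{-3/4}\big(a^2-\tfrac34ab\big)=\big(\tfrac7{40}y^{1/4}b^2\big)'+y^{-3/4}\big(a^2-\tfrac{11}{10}ab+\tfrac{49}{160}b^2\big).$$

The last bracket is nonnegative, so the tail contributes at least $-\frac7{20}P_\pm^2$ to $Q$. On the core the integrand is $\chi u''^2+\frac34u'^2-(\frac34xu'^2)'$. By (12) and (13),

$$\big\langle\chi u''^2+\tfrac34u'^2\big\rangle\ge1.5P^2+3\delta^2+0.75\varepsilon^2 .$$

The boundary terms contribute $-1.1\,(P^2+(\varepsilon+\delta)^2)$ to $\frac12Q$. Therefore

$$\tfrac12Q\ge1.9\delta^2-2.2\,\varepsilon\delta-0.35\varepsilon^2. \tag{15}$$

*Step 4: conclusion.* Add $n-3$ times (15) to (14), and subtract the right side of (8). The difference is affine in $n$. At $n=3$ and $n=\frac72$ it equals, respectively,

$$0.5\delta^2+0.5\,\varepsilon\delta+0.24\varepsilon^2\qquad\text{and}\qquad1.45\delta^2-0.6\,\varepsilon\delta+0.065\varepsilon^2 .$$

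Both are nonnegative, which proves (8).

For (9), keep the positive definite integral from (10) in place of its lower bound $12\xi_\pm^2$. It controls the tail part of $\|u\|_{\mathcal X}^2$. The numbers $U,\varepsilon,P,\delta,R$ control the core part. ∎

## 3. Stationarity forces dissipation

For $\theta\in\{0,\pm\frac23\}$ set

$$\omega_\theta=\tfrac12\chi+(x-\theta)\chi',\qquad J_\theta=\{\omega_\theta\ge0\}.$$

Each $J_\theta$ is a compact subinterval of the core, and $\omega_\theta/\chi\to-\frac14$ at infinity.

**Lemma 2.** *Let $n\in[3,\frac72]$. Let $u\in\mathcal X$ satisfy $u\ge0$, $u\not\equiv0$ and $D_n(u)\le0$. Then there is $\theta\in\{0,\pm\frac23\}$ such that $u>0$ on $J_\theta$ and*

$$\int\Big(\frac{4-n}2\chi+(x-\theta)\chi'\Big)u^{2-n}\,dx\in[-\infty,0). \tag{16}$$

*Proof.* By (9), $U>0$. Normalize $U=1$, so that $|\varepsilon|\le1$. We take $\theta=0$ if $|\varepsilon|\le\frac16$, and $\theta=\frac23$ if $\frac16\le\varepsilon\le1$. The remaining case follows by reflection.

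Write $\omega=\omega_\theta$, $J=J_\theta$ and $\lambda=n-3\in[0,\frac12]$. The integrand in (16) is $(\omega-\frac\lambda2\chi)u^{-1-\lambda}$, which is negative outside $J$. We will compare its integral over $J$ with its integral over the set $N$ in the table below. Put

$$m_j=\int_{N\cap[-1,1]}|\omega|(1-x^2)^j\,dx,\qquad m_j'=\int_{N\cap[-1,1]}x|\omega|(1-x^2)^j\,dx .$$

These are integrals of polynomials, listed to five decimals.

| | $\theta=0$ | $\theta=2/3$ |
|---|---|---|
| $\omega$ on the core | $(7-15x^2)/8$ | $(1-x)(7+15x)/8$ |
| $J$ | $[-\sqrt{7/15},\sqrt{7/15}]$ | $[-7/15,1]$ |
| $N$ | $\mathbb R\setminus J$ | $(-\infty,-7/15)$ |
| $k:=-\omega(-1)$ | $1$ | $2$ |
| $\int_J\omega$ | $0.79699$ | $0.98593$ |
| $m_0,\ m_1,\ m_2$ | $0.29699,\ 0.05593,\ 0.01547$ | $0.48593,\ 0.14311,\ 0.06067$ |
| $m_0',\ m_1'$ | $0,\ 0$ | $-0.40375,\ -0.10728$ |

On each tail contained in $N$ we have $|\omega|=\frac14(y+4k-1)y^{-7/4}$. Throughout $N$ we have $|\omega|\le k\chi$.

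*Step 1: the integral over $N$.* Define $\mu$ on $N$ by $\mu=|\omega|$ in the core and $\mu=ky^{-13/4}$ in the tails. Set

$$\mathcal L=\int_N\mu u,\qquad A=\int_N\sqrt{|\omega|\mu}.$$

Integrating over the tails in the variable $1/y$ gives

$$A=m_0+\tfrac79=1.0747\ldots\quad(\theta=0),\qquad A=m_0+\frac{16-2^{-1/2}}{21}=1.2141\ldots\quad(\theta=\tfrac23).$$

Consider the probability measure $d\nu=A^{-1}\sqrt{|\omega|\mu}\,dx$ on $N$, and let $W=\sqrt{|\omega|/\mu}$. Then $\int(u/W)\,d\nu=\mathcal L/A$. Two applications of Jensen's inequality give

$$\int_N|\omega|u^{-1-\lambda}=A\int W^{-\lambda}\Big(\frac uW\Big)^{-1-\lambda}d\nu\ \ge\ A\,e^{-\lambda\int\log W\,d\nu}\Big(\frac{\mathcal L}A\Big)^{-1-\lambda}.$$

We have $W=1$ in the core and $1\le W\le y^{5/4}$ in the tails. In the variable $1/y\in(0,1)$, the density of $\nu$ on a tail is proportional to $\sqrt{1+(4k-1)/y}$, which is increasing in that variable. So the mean of $\log y$ over a tail is at most $1$, and

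$$\int\log W\,d\nu\le\tfrac54(1-m_0/A).$$

By Bernoulli's inequality, $|\omega|+\frac\lambda2\chi\ge|\omega|(1+\frac1{2k})^\lambda$ on $N$. The number $e^{\frac54(1-m_0/A)}/(1+\frac1{2k})$ equals $1.647\ldots$ for $\theta=0$ and $1.693\ldots$ for $\theta=\frac23$. Hence

$$\int_N\big(\omega-\tfrac\lambda2\chi\big)u^{-1-\lambda}\le-\frac{A^2}{\mathcal L}\Big(\frac{1.7\,\mathcal L}A\Big)^{-\lambda}. \tag{17}$$

*Step 2: a convex criterion.* Let $V$ be a positive continuous function on $J$ and let $L>0$. Call $(V,L)$ *admissible* if

$$\text{(a)}\ \ \int_J\frac\omega V<\frac{A^2}L,\qquad\qquad\text{(b)}\ \ Ve^{\chi/(2\omega)}\ge\frac{1.7\,L}A\ \text{ in the interior of }J.$$

It suffices to show that $(u,\mathcal L)$ is admissible. Indeed, $\omega-\frac\lambda2\chi\le\omega e^{-\lambda\chi/(2\omega)}$ in the interior of $J$, so (b) gives

$$\int_J\big(\omega-\tfrac\lambda2\chi\big)u^{-1-\lambda}\le\Big(\frac{1.7\,\mathcal L}A\Big)^{-\lambda}\int_J\frac\omega u .$$

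Then (a) and (17) give (16). For $n=3$, condition (b) is not needed. Note also that $u>0$ on $J$ implies $\mathcal L>0$, by continuity.

Admissibility is preserved by increasing $V$ or decreasing $L$. The admissible pairs form a convex set, because $V\mapsto(\int_J\omega/V)^{-1}$ is concave.

*Step 3: bounds for $u$ and $\mathcal L$.* Let $d(\varepsilon)=(0.7125+2.65\varepsilon^2)^{1/2}$. By (8), the assumption $D_n(u)\le0$, and Cauchy–Schwarz, for all real coefficients,

$$\begin{aligned}&\alpha_1P+\alpha_2\delta+\alpha_3R+\alpha_+\xi_++\alpha_-\xi_-\\&\quad\le-\tfrac5{24}\alpha_1+0.3\,\varepsilon\alpha_2+d(\varepsilon)\Big(\tfrac{25}{36}\alpha_1^2+\tfrac14\alpha_2^2+\tfrac8{15}\alpha_3^2+\tfrac16\alpha_+^2+\tfrac16\alpha_-^2\Big)^{1/2}.\end{aligned}\tag{18}$$

Comparing coefficients shows that

$$\frac{(9+x^2)^2}{576}+\frac{x^2}{16}+\frac{2(1-x^2)}{45}\le(0.431+0.058x^2)^2 .$$

So (6) and (18) give, on the core,

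$$u\ge\underline u_\varepsilon:=1+\varepsilon x-(1-x^2)\Big(-\frac{9+x^2}{96}+0.15\,\varepsilon x+(0.431+0.058x^2)\,d(\varepsilon)\Big).$$

Next, (6) and (7) give

$$\begin{aligned}\mathcal L\le{}&m_0+m_0'\varepsilon-\Big(\frac{m_1}2-\frac{m_2}{20}\Big)P-\frac{m_1'}2\delta+\sqrt{\frac{m_1m_2}{12}}\,R\\&+\frac{20k}{69}\sum\Big(\frac{15}{16}U_\pm+\frac12P_\pm+\xi_\pm\Big),\end{aligned}$$

where the sum runs over the tails contained in $N$. With coefficients shown to four decimals, the right side is

$$\begin{aligned}&0.8405+0.2627P+0.0085R+0.2899(\xi_++\xi_-)&&(\theta=0),\\&1.0294-1.2371\varepsilon+0.2213P-0.2362\delta+0.0269R+0.5797\xi_-&&(\theta=\tfrac23).\end{aligned}$$

Applying (18) and rounding upward, we find

$$\mathcal L\le\bar L_\varepsilon:=\begin{cases}0.786+0.276\,d(\varepsilon),&\theta=0,\\0.984-1.307\varepsilon+0.324\,d(\varepsilon),&\theta=\frac23.\end{cases}$$

Since $d$ is convex, $\underline u_\varepsilon$ is concave and $\bar L_\varepsilon$ is convex in $\varepsilon$. By Step 2, it remains to check that $(\underline u_\varepsilon,\bar L_\varepsilon)$ is admissible at the endpoints of the two $\varepsilon$-intervals.

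*Step 4: the endpoints.* We have $d(\frac16)<0.887$ and $d(1)<1.834$. This gives the following bounds.

| case | $\bar L_\varepsilon<$ | $A^2/\bar L_\varepsilon>$ | $1.7\bar L_\varepsilon/A<$ |
|---|---|---|---|
| (i) $\theta=0,\ \varepsilon=\pm1/6$ | $1.031$ | $1.12$ | $1.64$ |
| (ii) $\theta=2/3,\ \varepsilon=1/6$ | $1.054$ | $1.39$ | $1.48$ |
| (iii) $\theta=2/3,\ \varepsilon=1$ | $0.272$ | $5.4$ | $0.39$ |

For $\varepsilon=\frac16$, the large bracket in $\underline u_\varepsilon$ is at most $0.289+0.025x+0.042x^2$. Hence, on the core,

$$\underline u_{1/6}\ge V_1:=0.711+\tfrac{17}{120}x+0.247x^2+0.025x^3+0.042x^4 .$$

Checking discriminants gives

$$V_1\ge0.711+\tfrac{17}{120}x+0.243x^2\ge\max\{0.69,\ 0.71+0.17x\}. \tag{19}$$

*Case (i).* By symmetry take $\varepsilon=\frac16$. On $J$, the even and odd parts of $V_1$ satisfy $V_e\ge0.711+0.247x^2$ and $|V_o|\le0.154|x|$. The harmonic mean of $V_1(x)$ and $V_1(-x)$ is therefore

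$$V_e-V_o^2/V_e\ge0.711+0.21x^2 .$$

The reciprocal of the right side is convex in $x^2\in[0,\frac7{15}]$. The $\omega$-weighted mean of $x^2$ over $J$ is $\frac15\cdot\frac7{15}$. Thus

$$\int_J\frac\omega{V_1}\le0.797\Big(\frac{0.8}{0.711}+\frac{0.2}{0.809}\Big)<1.10,$$

which gives (a). Since $\chi\ge2\omega$, we have $V_1e^{\chi/(2\omega)}\ge0.69\,e>1.87$, which gives (b).

*Case (ii).* Now $\omega$ is symmetric about the midpoint of $J$. By (19) and the convexity of $(0.71+0.17x)^{-1}$,

$$\int_J\frac\omega{V_1}\le\frac{0.986}2\Big(\frac1{0.63}+\frac1{0.88}\Big)<1.35,$$

which gives (a). Also $\chi-1.6\,\omega=0.35-1.6x+2.25x^2>0$, so $e^{\chi/(2\omega)}\ge e^{0.8}>2.2$ in the interior of $J$. Since $0.69\cdot2.2>1.51$, (b) follows.

*Case (iii).* The large bracket in $\underline u_1$ is at most $0.697+0.15x+0.096x^2$. So on $J$,

$$\underline u_1\ge(1+x)(0.303+0.547x+0.054x^2+0.096x^3)\ge V_2:=0.54(1+x)(x+0.55)>0 .$$

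Condition (a) follows from

$$\int_J\frac\omega{V_2}\le\frac{15}{8\cdot0.54}\int_J\frac{1-x}{1+x}\,dx=\frac{15}{4.32}\Big(2\log\frac{15}4-\frac{22}{15}\Big)<4.1 .$$

For (b), first let $x\ge0$. Then $V_2e^{\chi/(2\omega)}\ge0.297\cdot2.2>0.6$. For $x\le0$ in $J$ we have $\chi\ge\frac32$ and

$$V_2-0.2\,\omega=0.915x^2+0.637x+0.122>0 .$$

Using $e^s\ge es$, we get $V_2e^{\chi/(2\omega)}\ge0.1\,e\chi\geq 0.15\,e>0.40$. This proves (b) and the lemma. ∎

We now turn Lemma 2 into a stable inequality.

**Proposition 3.** *There are $n_0\in[2.95,3)$, $\kappa\in(0,0.02]$ and $X_0>1$ with the following property. Let $n\in[n_0,\frac72]$. Let $u\in\mathcal X$ be nonnegative, and positive on $[-X_0,X_0]$. Let $\rho\ge0$ satisfy $\chi\rho\in L^1(\mathbb R)$ and $\rho=u^{2-n}$ on $[-X_0,X_0]$. If*

$$\Big|\int\Big(\frac{4-n}2\chi+x\chi'\Big)\rho\Big|+\Big|\int\chi'\rho\Big|\le\kappa\int\chi\rho, \tag{20}$$

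*then $D_n(u)\ge\kappa\max_{[-1,1]}u^2$.*

*Proof.* Suppose not. For each large $j$ there is a counterexample $(n_j,u_j,\rho_j)$ for the parameters $n_0=3-1/j$, $\kappa=1/j$, $X_0=j$. By homogeneity we may assume $\max_{[-1,1]}u_j=1$. Pass to a subsequence with $n_j\to n\in[3,\frac72]$.

We have $|D_{n_j}(u_j)-D_n(u_j)|\le C|n_j-n|\,\|u_j\|_{\mathcal X}^2$. By (9), the sequence $(u_j)$ is bounded in $\mathcal X$. A subsequence converges weakly in $\mathcal X$, and locally uniformly, to some $u\ge0$ with $\max_{[-1,1]}u=1$. By (9), $D_n$ is weakly lower semicontinuous, so $D_n(u)\le0$.

Take $\theta$ from Lemma 2 and put

$$\Omega_j=\Big(\frac{4-n_j}2+\frac1j\Big)\chi+(x-\theta)\chi'\ \le\ \omega_\theta+\frac2j\chi .$$

By (20), $\int\Omega_j\rho_j\ge0$.

Choose a compact neighborhood $J'$ of $J_\theta$ on which $u>0$. On $J'$ the integrands $\Omega_j\rho_j$ converge uniformly. Outside $J'$ we have $\omega_\theta\le-c\chi$ for some $c>0$, so $\Omega_j\le0$ there for large $j$. Also $\rho_j\to u^{2-n}\in(0,\infty]$ pointwise. Fatou's lemma gives

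$$0\le\limsup_j\int\Omega_j\rho_j\le\int\Big(\frac{4-n}2\chi+(x-\theta)\chi'\Big)u^{2-n},$$

which contradicts (16). ∎

We fix these values of $n_0$, $\kappa$ and $X_0$ from now on.

## 4. The maximum principle

We return to $\mathbb T$. The next statement is deterministic. The terms $z$ and $f$ vanish for (1), and will absorb the noise for (4). Let $1/p=0.47$, and write $(f,\varphi)$ for the duality pairing.

**Proposition 4.** *Let $n\in[n_0,\frac72]$ and $0<T\le\infty$. Let $u\in C([0,T);H^1)\cap C((0,T);H^2)$ be positive, and put $v=u^{2-n}$. Let $z\in C([0,T);L^p)$ and $f\in C((0,T);H^{-2.05})$. Suppose that*

$$\frac d{dt}\int\varphi\,(v-z)=-(n-2)D_n[\varphi;u]+(f,\varphi)\quad\text{on }(0,T),\ \text{ for all }\varphi\in H^{2.05}(\mathbb T), \tag{21}$$

*and that*

$$\|u\|_{H^1}+\int\big(v+u^{-7/5}\big)+\|z\|_{L^p}+\|f\|_{H^{-2.05}}\le K\quad\text{on }(0,T). \tag{22}$$

*Then $u\ge c\big(n,K,\min u(0)\big)>0$ on $[0,T)\times\mathbb T$.*

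*Proof.* Constants $c,C$ depend only on $n$ and $K$. Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac14,\frac14]$. For $x_0\in\mathbb T$ and $0<r\le r_0\le1/(8X_0)$, define

$$\varphi_{x_0,r}(x)=\chi\Big(\frac{x-x_0}r\Big)\zeta^2(x-x_0),\qquad |x-x_0|\le\tfrac12 .$$

Set

$$I=\int\varphi_{x_0,r}\,v,\qquad Z=\int\varphi_{x_0,r}\,z,\qquad \gamma=\frac{4-n}2+\frac\kappa4\le0.53 .$$

We claim that, for $r_0$ small and then $\Lambda$ large,

$$\Psi(t,x_0,r):=r^{-\gamma}(I-Z)<\Lambda\qquad\text{on }[0,T)\times\mathbb T\times(0,r_0]. \tag{23}$$

*Step 1: estimates on the test functions.* The functions $\varphi=\varphi_{x_0,r}$, $r\partial_r\varphi$ and $r\partial_{x_0}\varphi$ are bounded by $C\chi((x-x_0)/r)$. Since $\chi\in L^{p'}(\mathbb R)$ and $1/p'=0.53$, Hölder's inequality gives

$$|Z|+|r\partial_rZ|+|r\partial_{x_0}Z|\le Cr^{0.53}\le Cr^\gamma. \tag{24}$$

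Also $\|\varphi''\|_{L^2}\le Cr^{-3/2}$ and $\|\varphi''\|_{BV}\le Cr^{-2}$. Use the first bound for Fourier modes below $1/r$ and the second for those above. This gives

$$\|\varphi\|_{H^{2.05}}\le Cr^{-1.55}. \tag{25}$$

*Step 2: first contact.* We have $I\le K$ and $I\le C\|v(t)\|_\infty r^{3/4}$. So if $\Lambda$ is large, depending on $r_0$ and $\min u(0)$, then $\Psi<\Lambda$ at $t=0$ and at $r=r_0$. The same holds for all sufficiently small $r$, locally uniformly in $t$.

If (23) fails, there is therefore a first time $t>0$, and a point $(x_0,r)$ with $0<r<r_0$, at which

$$\Psi=\Lambda,\qquad\partial_r\Psi=\partial_{x_0}\Psi=0,\qquad\partial_t\Psi\ge0 .$$

At this point (24) gives

$$I\ge(\Lambda-C)r^\gamma,\qquad|r\partial_rI-\gamma I|+|r\partial_{x_0}I|\le Cr^\gamma. \tag{26}$$

Define compactly supported functions on $\mathbb R$ by

$$\tilde u(X)=\zeta(rX)\,u(t,x_0+rX),\qquad\rho(X)=\zeta^2(rX)\,v(t,x_0+rX).$$

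Then $\rho=\tilde u^{2-n}$ on $[-X_0,X_0]$, and

$$I=r\int\chi\rho,\qquad r\partial_rI=-r\int X\chi'\rho,\qquad\Big|r\partial_{x_0}I+r\int\chi'\rho\Big|\le Cr .$$

By (26), the left side of (20) is at most $\big(\frac\kappa4+\frac C{\Lambda-C}\big)\int\chi\rho$. For large $\Lambda$, Proposition 3 applies and gives

$$D_n(\tilde u)\ge\kappa\max_{|x-x_0|\le r}u(t,x)^2\ge\kappa\,(2r/K)^{10/7}. \tag{27}$$

The last inequality uses $\int u^{-7/5}\le K$.

*Step 3: the contradiction.* In the difference $D_n[\varphi;u]-r^{-3}D_n(\tilde u)$, the terms containing $u_{xx}^2$ cancel. What remains is an integral of a combination of $u_xu_{xx}$, $uu_{xx}$, $u_x^2$, $uu_x$ and $u^2$. Its coefficients are smooth, supported in $\frac14\le|x-x_0|\le\frac12$, and bounded with their derivatives uniformly in $r$. After one integration by parts, the difference is bounded by $C\|u\|_{H^1}^2\le C$.

Combining this with (21), (25) and (27), we obtain

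$$0\le\partial_t(I-Z)\le-c\,r^{-11/7}+Cr^{-1.55}.$$

Here $c$ and $C$ do not depend on $r_0$ or $\Lambda$. Since $11/7>1.55$, this is impossible if $r_0$ is small. This proves (23).

*Step 4: the lower bound.* Fix $t$ and let $h=u(t,x_0)=\min u(t)$. If $h^2>r_0$ there is nothing to prove. Otherwise take $r=h^2$. By the $H^1$ bound, $u\le(1+K)h$ for $|x-x_0|\le r$. Hence, by (23) and (24),

$$c\,h^{4-n}\le I\le(\Lambda+C)h^{2\gamma}=(\Lambda+C)h^{4-n+\kappa/2}.$$

This bounds $h$ from below. ∎

## 5. Proofs of the theorems

### 5.1 Local theory and entropy dissipation

We use the following case of [AS, Theorem 1.6 and Propositions 1.7, 1.8]. Assume (3) and let $u_0$ be as in Theorem B. For any exponent $n$, equation (4) has a unique maximal positive solution $(u,\sigma)$, with $\sigma>0$ a.s. Its paths lie in

$$C([0,\sigma);H^\alpha)\cap L^2_{\rm loc}([0,\sigma);H^{\alpha+2})\quad\text{and in}\quad C((0,\sigma);C^2)\cap L^2_{\rm loc}((0,\sigma);H^3).$$

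For all $0<t_0<T<\infty$,

$$\mathbb P\Big(t_0<\sigma<T,\ \sup_{[t_0,\sigma)}\|u\|_{H^1}<\infty,\ \inf_{[t_0,\sigma)\times\mathbb T}u>0\Big)=0. \tag{28}$$

This includes the deterministic case $\psi_k=0$, in which $u$ is smooth for $t>0$. The mass $m=\int u$ is conserved.

We also use the entropies of [BBDK, BBD, BP]. For $\beta\in(-\frac12,1)$, define $G_\beta\ge0$ by $G_\beta''(u)=u^{\beta-n}$ and $G_\beta(1)=G_\beta'(1)=0$. If $\beta+2-n<0$, then

$$u^{\beta+2-n}\le C(1+G_\beta(u)). \tag{29}$$

Integration by parts gives $\int u^{\beta-1}u_x^2u_{xx}=\frac{1-\beta}3\int u^{\beta-2}u_x^4$. By Cauchy–Schwarz, $\frac{(1-\beta)^2}9\int u^{\beta-2}u_x^4\le\int u^\beta u_{xx}^2$. Consequently, for some $c_\beta>0$,

$$-\int u^\beta u_xu_{xxx}=\int u^\beta u_{xx}^2+\frac{\beta(1-\beta)}3\int u^{\beta-2}u_x^4\ \ge\ c_\beta\mathcal D_\beta, \tag{30}$$

where $\mathcal D_\beta=\int(u^\beta u_{xx}^2+u^{\beta-2}u_x^4)$.

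We fix an exponent $\beta_*$ as follows, and write $q=n-2-\beta_*$.

* If $n_0\le n\le\frac72$, take $\beta_*=-0.45$. Then $q\ge\max\{\frac75,n-2\}$, so $\int u^{-q}$ controls both integrals in (22).
* If $n>\frac72$, take $\beta_*\in(-\frac12,0]$ with $q>2$. In this case bounds on $\|u\|_{H^1}$ and $\int u^{-q}$ already give a lower bound on $u$. Indeed, if $h=\min u\le\frac12$, then

$$\int u^{-q}\ge(1+\|u\|_{H^1})^{-q}\,h^{2-q}. \tag{31}$$

### 5.2 Proof of Theorem A

On $(0,\sigma)$ we have

$$\frac d{dt}\int u_x^2=-2\int u^nu_{xxx}^2\le0,\qquad\frac d{dt}\int G_{\beta_*}(u)=\int u^{\beta_*}u_xu_{xxx}\le0 .$$

By (29), $\|u\|_{H^1}+\int u^{-q}$ is bounded on $[0,\sigma)$ in terms of $n$, $\min u_0$ and $\|u_0\|_{H^1}$.

If $n\le\frac72$, then (5) shows that Proposition 4 applies with $z=f=0$. If $n>\frac72$, we use (31). In both cases $u\ge c>0$ on $[0,\sigma)\times\mathbb T$, with $c$ as stated. By (28), $\sigma=\infty$.

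Finally, $\frac d{dt}\int u_x^2\le-2c^n(2\pi)^4\int u_x^2$, which gives exponential convergence. ∎

### 5.3 Proof of Theorem B

Fix $0<t_0<T<\infty$. We work on the event $\{\sigma>t_0\}$ and the time interval $[t_0,\sigma\wedge T)$.

As in [AS, §3], Itô's formula is applied after stopping when $1/\min u$, $\|u\|_{C^2}$ or $\int_{t_0}^t\|u\|_{H^3}^2$ becomes large. For $\int\varphi F(u)$ we use [DHV, Proposition A.1]. For $\int u_x^2$ we use the usual variational Itô formula. The letter $M$ denotes various continuous local martingales.

We need one standard fact. Suppose that $Y\geq0$ is a continuous semimartingale, $b,\mathcal D\ge0$ are adapted, and

$$dY+\mathcal D\,dt\le bY\,dt+dM .$$

Then $\sup Y+\int\mathcal D\,dt<\infty$ a.s. on $\{\int b\,dt<\infty\}$. Indeed, $e^{-\int b}Y+\int e^{-\int b}\mathcal D\,dt$ is a nonnegative local supermartingale, so it is a.s. bounded.

*Step 1: entropy.* By (3), $\sum_k\psi_k\psi_k'=0$. As in [DGGG], the gradient terms from the Itô and Stratonovich corrections cancel, leaving

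$$d\int G_\beta(u)=\Big(\int u^\beta u_xu_{xxx}+\frac12\int u^\beta\sum_k\psi_k'^2\Big)dt+dM .$$

We have $\int u^\beta\le C(1+m+\int G_\beta(u))$. This is clear for $\beta\ge0$, and follows from (29) for $\beta<0$. By (30) and the standard fact, for each $\beta\in(-\frac12,1)$,

$$\sup_t\int G_\beta(u)+\int_{t_0}^{\sigma\wedge T}\mathcal D_\beta\,dt<\infty\quad\text{a.s.} \tag{32}$$

*Step 2: energy.* Let $E=1+\int u_x^2$ and $\beta=\max\{0,n-5\}\in[0,1)$. Itô's formula, (3) and Young's inequality give

$$\begin{aligned}dE&\le C\int\big(u^{n-2}u_{xx}^2+u^{n-4}u_x^4+u^n\big)dx\,dt+dM\\&\le C\|u\|_\infty^{n-2-\beta}\big(\mathcal D_\beta+\|u\|_\infty^{\beta+2}\big)dt+dM .\end{aligned}$$

The oscillation of $u^{3/2}$ is at most $\frac32(mE)^{1/2}$. The oscillation of $u^{(\beta+2)/4}$ is at most $C\mathcal D_\beta^{1/4}$. Since $\min u\le m$, it follows that

$$\|u\|_\infty^3\le C_mE,\qquad\|u\|_\infty^{\beta+2}\le C_m(1+\mathcal D_\beta).$$

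Because $0\le n-2-\beta\le3$, we obtain $dE\le C_m(1+\mathcal D_\beta)E\,dt+dM$. By (32), (29) and the standard fact,

$$\sup_{[t_0,\sigma\wedge T)}\Big(\|u\|_{H^1}+\int u^{-q}\Big)<\infty\quad\text{a.s.} \tag{33}$$

*Step 3: positivity.* We claim that

$$\inf_{[t_0,\sigma\wedge T)\times\mathbb T}u>0\quad\text{a.s.} \tag{34}$$

For $n>\frac72$ this follows from (31) and (33). So let $n\le\frac72$ and put $v=u^{2-n}$. For smooth $\varphi$, Itô's formula gives

$$d\int\varphi v=\big(-(n-2)D_n[\varphi;u]+(f_0,\varphi)\big)dt+\sum_k(h_k,\varphi)\,dB^k, \tag{35}$$

where

$$f_0=-\frac{C_\psi n^2(n-2)}8(\log u)_{xx}+\frac{(n-1)(n-2)}2\sum_k\psi_k'^2,\qquad h_k=n\big(\psi_k\sqrt v\big)_x-(2n-2)\psi_k'\sqrt v .$$

These satisfy

$$\|f_0\|_{H^{-2}}^2+\sum_k\|h_k\|_{H^{-1}}^2\le C\Big(1+\int u+\int v\Big). \tag{36}$$

Let $\tau_j$ be the first time in $[t_0,\sigma\wedge T)$ at which the quantity in (33) is at least $j$. Put $\tau_j=\sigma\wedge T$ if there is no such time, and $\tau_j=t_0$ on $\{\sigma\le t_0\}$. Let $\mathcal A=(1-\partial_x^2)^{1.04}$, and define

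$$z(t)=\sum_k\int_{t_0}^te^{-(t-s)\mathcal A}\,\mathbf 1_{\{s<\tau_j\}}h_k(s)\,dB^k_s .$$

By (36), the family $(\mathbf 1_{\{s<\tau_j\}}h_k)_k$ is uniformly bounded in $\ell^2(H^{-1})$. The operator $\mathcal A$ is positive and self-adjoint on $H^{-1}$. The factorization method [DZ, §5.3] therefore shows that $z$ has continuous paths in the domain of $\mathcal A^\vartheta$, for every $\vartheta<\frac12$. That domain is $H^{-1+2.08\vartheta}$. In particular, a.s.,

$$z\in C([t_0,T];H^{0.03})\subset C([t_0,T];L^p),\qquad\mathcal Az\in C([t_0,T];H^{-2.05}).$$

On $[t_0,\tau_j)$ we have $dz=-\mathcal Az\,dt+\sum_kh_k\,dB^k$ in the weak sense. Subtracting this from (35) removes the stochastic integral. We obtain (21) on $(t_0,\tau_j)$ with $f=f_0+\mathcal Az$. It holds a.s. in time-integrated form for a countable dense set of smooth $\varphi$. By continuity it then holds for all $\varphi\in H^{2.05}$, and the time integrand is continuous.

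For almost every path, (22) holds on $(t_0,\tau_j)$ with some finite $K$. Proposition 4, applied pathwise, shows that $u$ is bounded away from zero on $[t_0,\tau_j)\times\mathbb T$. By (33), a.s. $\tau_j=\sigma\wedge T$ for all large $j$. This proves (34).

*Step 4: conclusion.* By (28), (33) and (34), $\mathbb P(t_0<\sigma<T)=0$. Letting $t_0\downarrow0$ and $T\uparrow\infty$ gives $\sigma=\infty$ a.s. Uniqueness and the stated regularity are part of the local theory. ∎
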